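\documentclass[11pt]{article}
\usepackage[margin=.8in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assume}{Assumption}
\renewcommand{\theassume}{\Alph{assume}}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\cN{\mathcal N}
\def\cF{\mathcal F}
\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\cS{\mathcal S}
\def\one{\mathbf 1}
\def\ind{\mathrm I}
\def\eps{\varepsilon}
\def\sH{\mathsf H}
\def\sI{\mathsf I}
\def\sD{\mathsf D}
\def\Law{\operatorname{Law}}
\def\Var{\operatorname{Var}}
\def\tod{\xrightarrow{(d)}}

\title{The $\ell_r$-Grothendieck problem and $r\to p$ norms\\ for L\'evy matrices of every index}
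\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_n$ be a symmetric $n\times n$ matrix whose upper-triangular entries are i.i.d.\ with a regularly varying tail of index $\alpha\in(0,2)$. Let $\cN(A_n)$ be its $r\to p$ norm with $p<r$, or the value of its $\ell_r$-Grothendieck problem with $r>2$ and $p=r/(r-1)$. Put $\gamma=1/p-1/r$. Ramanan and Xie obtained limit laws for $\cN(A_n)$ when $\alpha$ lies below certain thresholds, and left the remaining indices open. We show that $\cN(A_n)^{1/\gamma}$ has $\alpha\gamma$-stable fluctuations for every $\alpha\in(0,2)$, with no further condition on the entries. We also locate $\cN(A_n)$ in every regime. When a nonzero mean dominates, the centering is explicit. For centered entries there is a transition at $\alpha\gamma=1$. Beyond it, under tail balance, the rescaled value converges to a positive constant. This last statement rests on a result of independent interest: the free energy of every finite spin system with real-valued pair interactions on a sparse Erd\H os--R\'enyi graph converges, with no convexity assumption.
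\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).} Primary: 60B20, 60E07; Secondary: 60F05, 15A60, 05C80, 82B44.

\section{Introduction}

\subsection{Motivation and Context}

We study two optimization problems attached to a real symmetric $n\times n$ matrix $A$:
\begin{enumerate}
\item the $\ell_r$-Grothendieck problem, with value $M_r(A)\coloneqq\max_{\|x\|_r\le1}x^\top Ax$;
\item the $r\to p$ operator norm $\|A\|_{r\to p}\coloneqq\max_{\|x\|_r\le 1}\|Ax\|_p$.
\end{enumerate}
The first interpolates between the top eigenvalue ($r=2$) and the ground state energy of an Ising spin glass ($r=\infty$). The second is its bilinear counterpart, and $M_r(A)\le\|A\|_{r\to r^*}$.

Suppose the entries of $A$ are i.i.d.\ up to symmetry and heavy-tailed with index $\alpha\in(0,2)$. When $r\le2$ in the first problem, or $r\le p$ in the second, the largest entry determines the value and the limit law is Fr\'echet \cite{RX}. We therefore take $r>2$, respectively $r>p$. Maximizers can then spread over many coordinates, and the bulk of the matrix competes with its extremes.

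\medskip\noindent
{\bf Q.} How large are $M_r(A)$ and $\|A\|_{r\to p}$, and how do they fluctuate, once a few large entries no longer determine them?

\subsection{Discussion of Related Prior Work}

Write $\gamma=1/p-1/r$, with $p=r^*$ for $M_r$. Ramanan and Xie \cite{RX} proved that the rescaled value converges to a power of a stable law when $\alpha<\alpha_*\coloneqq2/(1+\gamma)$, and for centered entries when $\alpha<\min\{2,1/\gamma\}$. For entries with nonzero mean, $1<p<r<\infty$ and $\alpha_*<\alpha<\bar\alpha_{*,2}$, they found stable fluctuations around a deterministic term. For $M_r$ their threshold is $\bar\alpha_{*,2}=(r+2)/r$. They pose the larger values of $\alpha$ as an open problem. The spectral case is treated in \cite{Sosh,ABP}, and light-tailed entries in \cite{CS,DMR,LS}.

The value $M_\infty$ is essentially the ground state energy of the L\'evy spin glass. For symmetric couplings with $1<\alpha<2$, the free energy of that model was shown to converge by Jagannath and Lopatto \cite{JL} and by Chen, Kim and Sen \cite{CKS}, through comparison with a sparse graph. The latter paper also treats $\alpha\le1$, and proves stable fluctuations of the free energy at high temperature.

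On sparse random graphs, convergence of the free energy is known for interactions with a suitable convexity property \cite{BGT,Gam}. For several such models the M\'ezard--Parisi formula was recently proved \cite{OAI,Pan1,Pan2}. The general question, raised in \cite{Gam}, has to our knowledge remained open. For Gaussian mean-field models, Ho \cite{Ho} proved convergence without convexity by comparing the sizes $n$ and $kn$. That proof uses the Brascamp--Lieb inequality, and so depends on log-concavity of the disorder.

\subsection{Summary of Results and Open Problems}

Let $\cN$ denote either of the two values. Our results cover all $\alpha\in(0,2)$ and all $1\le p<r\le\infty$.
\begin{enumerate}
\item For every entry distribution, $\cN(A_n)^{1/\gamma}$ has $\alpha\gamma$-stable fluctuations (Theorem~\ref{thm:fluct}). The largest entries thus govern the fluctuations even when they do not contribute to the leading order. This differs from the expectation in \cite{RX} that small entries take over.
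\item For centered entries, $\cN(A_n)$ has an explicit deterministic equivalent at $\alpha\gamma=1$. For $\alpha\gamma>1$ and balanced tails it is asymptotic to a positive constant times $n^{\gamma+1/\alpha}$, up to a known slowly varying factor (Theorem~\ref{thm:centered}). The same theorem covers $M_r$ with negative mean.
\item For the other nonzero means, we compute the centering to the precision of the fluctuations (Theorem~\ref{thm:mean}). The limit law found in \cite{RX} for $\alpha<\bar\alpha_{*,2}$ persists up to $\min\{2,1/\gamma\}$. From $1/\gamma$ on, the centering contains a further term.
\item The free energy of a finite spin system on a sparse random graph always converges (Theorem~\ref{thm:sparse}). This supplies the constant in item 2.
\end{enumerate}
We do not obtain a formula for that constant. In the setting of item 2, the centering of the fluctuations is an expectation that we evaluate only to leading order. Indices $\alpha\ge2$ are not treated.

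\subsection{Common Notation}

We write $[n]=\{1,\dots,n\}$, $p^*$ for the conjugate exponent, $\one$ for the all-ones vector, $\bar x=n^{-1}\sum_ix_i$, and $\ind\{\cdot\}$ for an indicator. An event holds \emph{whp} if its probability tends to one. The symbols $O_P$ and $o_P$ refer to convergence in probability. We write $X_n\lesssim k_n$ if $X_n\le n^\delta k_n$ whp for every $\delta>0$. The positive constants $c,C$ may change from line to line. For a matrix $V$, let $\ell_i(V)=\sum_j|v_{ij}|$ and $R(V)=\max_i\ell_i(V)$.

\section{Main results}\label{s:main}

\subsection{Assumption on the random matrix}

\begin{assume}\label{A}
The entries of the symmetric matrix $A_n=(a_{ij})$ on and above the diagonal are independent copies of a random variable $a$. The tail $\bar F(x)=\P(|a|>x)$ is regularly varying with index $-\alpha$, where $\alpha\in(0,2)$.
\end{assume}

When $\alpha>1$ we put $\mu=\E a$. The typical sizes of the largest entry in the matrix and in one row are
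\[
b_n=\inf\Big\{x:\bar F(x)\le\tfrac2{n(n+1)}\Big\}=n^{2/\alpha+o(1)},\qquad c_n=\inf\Big\{x:\bar F(x)\le\tfrac1n\Big\}=n^{1/\alpha+o(1)}.
\]
For $\eps\in(0,\infty]$, let $A_n^{[\eps]}$ be $A_n$ with all entries of modulus greater than $\eps b_n$ replaced by zero.

Throughout, $\cN$ is either $\|\cdot\|_{r\to p}$ with $1\le p<r\le\infty$, or $M_r$ with $2<r\le\infty$ and $p=r^*$. We set
\[
q=p^*,\qquad \gamma=1-\frac1r-\frac1q\in(0,1],\qquad\theta=\frac1\gamma .
\]
Let $(\zeta_k)$ be a Poisson process on $(0,\infty)$ with intensity $\alpha x^{-\alpha-1}dx$, and define
\begin{equation}\label{eq:S}
\cS=\lim_{\eps\downarrow0}\Big(\sum_k\zeta_k^\theta\,\ind\{\zeta_k>\eps\}-\int_\eps^1\alpha x^{\theta-\alpha-1}dx\Big).
\end{equation}
The limit exists because $\alpha<2\theta$, and it is a totally skewed $\alpha\gamma$-stable variable. If $\alpha\gamma<1$, then $Y\coloneqq\sum_k\zeta_k^\theta$ is finite and equals $\cS+\alpha/(\theta-\alpha)$.

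\subsection{The L\'evy--Grothendieck problem and the $r\to p$ norm}

\begin{theorem}\label{thm:fluct}
Suppose Assumption~\ref{A} holds, and let $m_n=\E\big[\cN(A_n^{[1]})^\theta\big]$. Then
\[
\frac{\cN(A_n)^\theta-m_n}{2b_n^\theta}\tod\cS .
\]
\end{theorem}

Whenever $m_n/b_n^\theta\to\infty$, a Taylor expansion turns this into
\begin{equation}\label{eq:delta}
\frac{m_n^{1-\gamma}}{2\gamma b_n^\theta}\big(\cN(A_n)-m_n^\gamma\big)\tod\cS .
\end{equation}
The reason for taking the power $\theta$ is that $\cN^\theta$ is additive over direct sums and has a Lipschitz constant controlled by row sums. The next two theorems locate $m_n$. Between them they cover every value of the mean.

\begin{theorem}\label{thm:centered}
Suppose Assumption~\ref{A} holds. If $\alpha>1$, assume that $\mu=0$, or that $\mu<0$ and $\cN=M_r$.
\begin{enumerate}[(a)]
\item If $\alpha\gamma<1$, then $b_n^{-1}\cN(A_n)\tod(2Y)^\gamma$.
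\item If $\alpha\gamma=1$, then $\cN(A_n)^\theta/(\Lambda_n+\rho_n)\to1$ in probability, where
\[
\Lambda_n=n^2\,\E\big[|a|^\alpha\ind\{c_n<|a|\le b_n\}\big].
\]
Here $\rho_n=0$ if $\alpha>1$. If $\alpha=1$, then $\rho_n$ is the modulus (for the norm) or the positive part (for $M_\infty$) of $n^2\E[a\ind\{|a|\le c_n\}]$.
\item If $\alpha\gamma>1$ and $\P(a>x)/\bar F(x)\to p_+\in[0,1]$, then there is a constant $\mathsf e\in(0,\infty)$ with
\[
\frac{\cN(A_n)}{n^\gamma c_n}\to\mathsf e\quad\text{in probability.}
\]
It depends only on $\cN$, $\alpha$, $p_+$, and on whether $\mu=0$ or $\mu<0$.
\end{enumerate}
In cases (b) and (c), \eqref{eq:delta} holds, with $m_n\sim\Lambda_n+\rho_n$ and $m_n\sim\mathsf e^\theta nc_n^\theta$ respectively.
\end{theorem}

Apart from the case of negative mean, part (a) is due to \cite{RX}. We include a short proof. As an example of (b), centered entries with $\bar F(x)\sim x^{-\alpha}$ and $\alpha=1/\gamma>1$ give $\cN(A_n)\sim(n^2\log n)^{1/\alpha}$.

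For the remaining means we need some notation. Let $w_r(x)=|x|^r/r$ for $r<\infty$. Let $w_\infty$ equal $0$ on $[-1,1]$ and $+\infty$ elsewhere. Put
\[
V_r(x)=w_r(x)-x+1-\frac1r\ge0,\qquad\varphi(t)=2\max_{x,y\in\R}\big\{txy-V_r(x)-V_q(y)\big\}.
\]
For example, $\varphi(t)=2(|1+t|-1)$ when $r=q=\infty$.

\begin{theorem}\label{thm:mean}
Suppose Assumption~\ref{A} holds with $\alpha>1$ and $\mu\ne0$. If $\cN=M_r$, assume that $\mu>0$.
\begin{enumerate}[(a)]
\item If $\alpha\gamma<1$, then $\big(\cN(A_n)^\theta-n^{1+\theta}|\mu|^\theta\big)/(2b_n^\theta)\tod Y$.
\item If $\alpha\gamma\ge1$, then Theorem~\ref{thm:fluct} and \eqref{eq:delta} hold with $m_n$ replaced by
\[
\tilde m_n=(n|\mu|)^\theta\Big(n+\theta\binom n2\E\Big[\varphi\Big(\frac{a-\mu}{n\mu}\Big)\ind\{|a|\le b_n\}\Big]\Big)\sim n^{1+\theta}|\mu|^\theta .
\]
\end{enumerate}
\end{theorem}

Part (a) includes the boundary case $\alpha=\alpha_*$. For $\alpha_*<\alpha<\min\{2,1/\gamma\}$ it gives
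\[
b_n^{-\theta}n^{\theta-\gamma}\big(\cN(A_n)-n^{1+\gamma}|\mu|\big)\tod2\gamma|\mu|^{1-\theta}\,Y,
\]
which is the law obtained in \cite[Theorems 2.8 and 2.13]{RX} for $\alpha<\bar\alpha_{*,2}$.

\begin{corollary}\label{cor:ground}
Theorems~\ref{thm:fluct}--\ref{thm:mean} for $\cN=M_\infty$ remain true when $M_\infty(A_n)$ is replaced by $\max_{\sigma\in\{\pm1\}^n}\sigma^\top A_n\sigma$. In particular, the ground state energy of the L\'evy spin glass has $\alpha$-stable fluctuations of order $b_n$ for every $\alpha\in(0,2)$.
\end{corollary}

\subsection{Spin systems on sparse random graphs}

Fix finite sets $\Sigma$ and $\mathcal J$, a probability $\varrho$ on $\mathcal J$, and $d>0$. Fix also a function $\psi:\mathcal J\times\Sigma^2\to\R$ and a Lipschitz function $U$ on the probability measures on $\Sigma$. An \emph{edge} on $[N]$ is a triple $e=(i,j,J)$. Under the law $P$, its endpoints $i,j$ are uniform on $[N]$, its mark $J$ has law $\varrho$, and the three are independent. For an array $u=(u_i)_{i\in[N]}$, write $u_e=(J,u_i,u_j)$, and let $\lambda_u$ be the empirical law of $u$. Let $G_N$ be a list of $\lfloor dN\rfloor$ independent edges with law $P$, and define
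\[
\mathcal H_N(\sigma)=\sum_{e\in G_N}\psi(\sigma_e)+NU(\lambda_\sigma),\qquad f_N=\frac1N\E\log\sum_{\sigma\in\Sigma^N}e^{\mathcal H_N(\sigma)} .
\]

\begin{theorem}\label{thm:sparse}
The sequence $f_N$ converges, and $N^{-1}\max_\sigma\mathcal H_N(\sigma)$ converges in probability to a constant.
\end{theorem}

One consequence is that the minimum bisection of $G_N$, divided by $N$, converges; its large-$d$ behavior was found in \cite{DMS}. To see this, take $N$ even, $\Sigma=\{\pm1\}$, $\psi=-\ind\{\sigma_i\ne\sigma_j\}$ and $U(\lambda)=-4d\,|\lambda(1)-\frac12|$. Moving the $s$ vertices of lowest degree out of the larger side cuts at most $4ds$ further edges, so the maximum is attained at a bisection.

\subsection{Organization of the rest of the paper}

Sections~\ref{s:fluct}, \ref{s:centered} and \ref{s:mean} prove Theorems~\ref{thm:fluct}, \ref{thm:centered} and \ref{thm:mean}. Section~\ref{s:sparse} proves Theorem~\ref{thm:sparse} and can be read independently.

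\section{Proof of Theorem \ref{thm:fluct}}\label{s:fluct}

We drop the subscript of $A_n$ and abbreviate $\|\cdot\|=\|\cdot\|_{r\to p}$. Note that $\cN$ is nonnegative and convex, and that $|\cN(V)-\cN(W)|\le\|V-W\|$. We use two standard facts without further comment. The first is Karamata's theorem \cite{BGTe}: as $x\to\infty$,
\[
\E[|a|^s\ind\{|a|\le x\}]\sim\tfrac{\alpha}{s-\alpha}x^s\bar F(x)\quad(s>\alpha),\qquad\E[|a|^s\ind\{|a|>x\}]\sim\tfrac{\alpha}{\alpha-s}x^s\bar F(x)\quad(s<\alpha).
\]
The second is Rosenthal's inequality \cite{BLM}: $\E(\sum Y_i)^s\le C_s[(\sum\E Y_i)^s+\sum\E Y_i^s]$ for independent $Y_i\ge0$ and $s\ge1$.

\subsection{A Lagrangian formulation}

For symmetric $V$, define
\begin{equation}\label{eq:Phi}
\Phi(V)=\max_{x,y\in\R^n}\Big\{y^\top Vx-\sum_iw_r(x_i)-\sum_iw_q(y_i)\Big\}.
\end{equation}
When $\cN=M_r$, this maximum and all similar ones below are restricted to $y=x$.

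\begin{lemma}\label{l:det}
Let $V,W$ be symmetric matrices.
\begin{enumerate}[(a)]
\item $\Phi(V)=\gamma\,\cN(V)^\theta$, and a maximizer satisfies $\|x\|_r=\cN(V)^{\theta/r}$ if $r<\infty$, and likewise for $y$. The function $\cN^\theta$ is additive over direct sums, and equals $2|t|^\theta$ at $\left(\begin{smallmatrix}0&t\\t&0\end{smallmatrix}\right)$.
\item $|\cN(V)^\theta-\cN(W)^\theta|\le\theta\max\{R(V),R(W)\}^{\theta-1}\sum_{i,j}|v_{ij}-w_{ij}|$.
\item Given a partition of $[n]$, deleting all entries that join different classes does not increase $\cN$.
\item {\rm\cite[Lemma 4.2]{RX}} $\|V\|^\theta\le\sum_i\ell_i(V)^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Optimize first over the directions of $x$ and $y$. Young's inequality gives $\cN st\le\gamma\cN^\theta+w_r(s)+w_q(t)$, with equality at $s=\cN^{\theta/r}$, $t=\cN^{\theta/q}$. The other statements follow from \eqref{eq:Phi}.

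(b) Let $(x,y)$ be a maximizer for $V$, and put $s=\|x\|_\infty$, $t=\|y\|_\infty$. If $r<\infty$, the first-order condition $|x_j|^{r-1}=|(Vy)_j|$ gives $s\le(R(V)st)^{1/r}$. If $r=\infty$, this reads $s\le1$ and holds trivially. In the same way $t\le(R(V)st)^{1/q}$. Multiplying the two bounds gives $st\le R(V)^{\theta-1}$. Finally, $\Phi(V)-\Phi(W)\le y^\top(V-W)x$.

(c) The new matrix is the average of $DVD$ over the diagonal sign matrices $D$ that are constant on classes, and $\cN(DVD)=\cN(V)$.
\end{proof}

\begin{lemma}\label{l:rows}
For fixed $K,s\in(0,\infty)$, we have $n\E[|a|\ind\{|a|\le Kb_n\}]\le n^{-c}b_n$ for large $n$, and $\E R(A^{[K]})^s=O(b_n^s)$. Also $R(A)=O_P(b_n)$.
\end{lemma}

\begin{proof}
The first quantity is at most $nb_n^{(1-\alpha)_++o(1)}=b_nn^{1-2\min\{1,1/\alpha\}+o(1)}$. For the second claim we may take $s$ large. Summing Rosenthal's inequality over the rows gives
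\[
\E R(A^{[K]})^s\le Cn(n^{-c}b_n)^s+Cn^2\E[|a|^s\ind\{|a|\le Kb_n\}]=O(b_n^s).
\]
The last claim follows since $\limsup_n\P(A\ne A^{[K]})\le K^{-\alpha}$.
\end{proof}

\subsection{Separating the large terms}

\begin{proposition}\label{p:split}
For fixed $0<\eps<K\le\infty$,
\[
\cN(A^{[K]})^\theta=\cN(A^{[\eps]})^\theta+2\sum_{i<j}|a_{ij}|^\theta\ind\{\eps b_n<|a_{ij}|\le Kb_n\}+o_P(b_n^\theta).
\]
\end{proposition}

\begin{proof}
Let $B=A^{[\eps]}$ and $L=A^{[K]}-B$. Each entry of $L$ is nonzero with probability $O(n^{-2})$. So whp $L$ has zero diagonal and at most one nonzero entry per row. Let $I$ be the set of nonzero rows of $L$. Obtain $B^\circ$ from $B$ by setting the rows and columns in $I$ to zero. By independence and Lemma~\ref{l:rows},
\[
\E\sum_{i\in I}\ell_i(B)\le n^3\,\bar F(\eps b_n)\,\E|B_{11}|=o(b_n).
\]
By Lemmas~\ref{l:det}(b) and \ref{l:rows}, replacing $B$ with $B^\circ$ changes both $\cN(B)^\theta$ and $\cN(B+L)^\theta$ by $o_P(b_n^\theta)$. Since $B^\circ+L$ is a direct sum, Lemma~\ref{l:det}(a) completes the proof.
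\end{proof}

\subsection{Concentration of the remaining terms}

\begin{proposition}\label{p:var}
There is $C$ such that $\limsup_nb_n^{-2\theta}\Var\big(\cN(A^{[\eps]})^\theta\big)\le C\eps^{2-\alpha}$ for all $\eps\in(0,1]$.
\end{proposition}

\begin{proof}
Let $B=A^{[\eps]}$, and resample one entry $B_{ij}$ as $\tilde B_{ij}$. Let $R_{ij}\le R(A^{[1]})$ be the largest row sum of $B$ with this entry omitted. It is independent of $(B_{ij},\tilde B_{ij})$. By Lemma~\ref{l:det}(b), the resampling changes $\cN^\theta$ by at most $2\theta(R_{ij}+b_n)^{\theta-1}|B_{ij}-\tilde B_{ij}|$. The Efron--Stein inequality and Lemma~\ref{l:rows} bound the variance by $Cb_n^{2\theta-2}n^2\E B_{11}^2$. Finally, $n^2\E B_{11}^2\sim\frac{2\alpha}{2-\alpha}\eps^{2-\alpha}b_n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
The point process $\{|a_{ij}|/b_n:i<j\}$ converges to $\{\zeta_k\}$. Put $Z_\eps=\cN(A^{[\eps]})^\theta/(2b_n^\theta)$. For $\eps<1$, Proposition~\ref{p:split} gives $Z_1-Z_\eps\tod\sum_k\zeta_k^\theta\ind\{\eps<\zeta_k\le1\}$. This sequence is tight and has bounded variance by Proposition~\ref{p:var}, so it is bounded in $L^2$. Hence $\E(Z_1-Z_\eps)\to\int_\eps^1\alpha x^{\theta-\alpha-1}dx$. Now write
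\[
Z_\infty-\E Z_1=\big[(Z_\infty-Z_\eps)-\E(Z_1-Z_\eps)\big]+(Z_\eps-\E Z_\eps).
\]
The bracket converges in law to the expression inside the limit in \eqref{eq:S}. The last term has variance at most $C\eps^{2-\alpha}+o(1)$. Let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
A quadratic form with zero diagonal attains its maximum over $[-1,1]^n$ at a vertex. The two values therefore differ by at most $2\sum_i|a_{ii}|=o_P(b_n)$.
\end{proof}

\section{Proof of Theorem \ref{thm:centered}}\label{s:centered}

\subsection{Auxiliary results}

The first lemma is a variant of the decomposition used in \cite{RX}.

\begin{lemma}\label{l:decomp}
Fix $\eta>0$ and let $\tau=n^{1/\alpha+\eta}$. Write $A=S+L$, where $S$ keeps the entries of modulus at most $\tau$.
\begin{enumerate}[(a)]
\item For some constant $\kappa$, whp $L$ has zero diagonal and every component of the graph of its nonzero entries has at most $\kappa$ vertices.
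\item If $\alpha\le1$, then $R(S)\lesssim\tau$.
\item If $\alpha>1$ and $S_0=S-\mu\one\one^\top$, then $\|S_0\|_{2\to2}+\|S_0\one\|_\infty\lesssim\tau$. If also $1/\alpha+\eta<1$, then $R(S)\le Cn$ whp.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $n\bar F(\tau)=n^{-\alpha\eta+o(1)}$. So the expected number of loops tends to zero, as does the expected number of trees with $\kappa>1/(\alpha\eta)$ edges. This gives (a).

Next, $n\E S_{11}^2=o(\tau^2)$. If $\alpha\le1$, then $n\E|S_{11}|=o(\tau)$. If $\alpha>1$, then $n|\E S_{11}-\mu|=o(\tau)$ and $\E|S_{11}|\le\E|a|$. Parts (b) and (c) follow from the scalar and matrix Bernstein inequalities \cite{Tropp}, which give deviations of size $O(\tau\log n)$.
\end{proof}

\begin{lemma}\label{l:small}
Suppose $\gamma>1/2$, and let $s=1/(2\gamma-1)$. Let $W$ be symmetric with bounded i.i.d.\ entries on and above the diagonal, and put $D_i=\sum_jW_{ij}^2$. Then
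\[
\E\|W-\E W\|\le Cn^\gamma(\E D_1^s)^{1/(2s)}.
\]
\end{lemma}

\begin{proof}
By symmetrization, it suffices to bound $\E\|W'\|$, where $W'$ is $W$ with independent random signs attached symmetrically. Let $\Gamma_r$ be the set of integer vectors with $\|x\|_r\le2n^{1/r}$. These have $\|x\|_1\le2n$, so $|\Gamma_r|\le C^n$. A vector with $\|x\|_r\le n^{1/r}$ is a convex combination of its coordinatewise roundings, which lie in $\Gamma_r$. Thus $n^{1-\gamma}\|W'\|\le\max_{x\in\Gamma_r,\,y\in\Gamma_q}y^\top W'x$.

Given $W$, each $y^\top W'x$ is subgaussian with variance proxy at most
\[
2\sum_{i,j}W_{ij}^2x_j^2y_i^2\le Cn^{2(1-\gamma)}\Big(\sum_iD_i^s\Big)^{1/s}.
\]
Here we applied Lemma~\ref{l:det}(d) to $(W_{ij}^2)$ with exponents $r/2$ and $q/2$, for which $1-2/r-2/q=1/s$. The subgaussian maximal inequality gives $\E\|W'\|\le C\sqrt n\,\E(\sum_iD_i^s)^{1/(2s)}$, and Jensen's inequality finishes the proof.
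\end{proof}

In parts (b) and (c) we have $\theta\le\alpha<2$. Hence $\gamma>1/2$ and $r,q>2$. If $W$ consists of the entries of $A/c_n$ of modulus at most $\eps\le1$, then Lemma~\ref{l:small} and Rosenthal's inequality give
\begin{equation}\label{eq:small}
\limsup_n\,n^{-\gamma}\,\E\|W-\E W\|\le C\eps^{c}.
\end{equation}

\subsection{The case $\alpha\gamma<1$}

Use Lemma~\ref{l:decomp} with $\eta$ small. If $\alpha\le1$, then $\|S\|\le n^\gamma R(S)=o_P(b_n)$, because $\gamma<1/\alpha$. If $\alpha>1$, then $\cN(\mu\one\one^\top)=0$, so H\"older's inequality gives
\[
\cN(S)\le\|S_0\|\le n^{\max\{\gamma,1/2\}}\|S_0\|_{2\to2}=o_P(b_n).
\]
By Lemma~\ref{l:det}(d), whp $\|A^{[\eps]}-S\|^\theta\le\kappa^\theta\sum_{i,j}|A^{[\eps]}_{ij}|^\theta$. The right side has mean at most $C\eps^{\theta-\alpha}b_n^\theta$ for large $n$. So $\cN(A^{[\eps]})/b_n$ is negligible as $n\to\infty$ and then $\eps\downarrow0$. Proposition~\ref{p:split} with $K=\infty$ now gives (a).

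\subsection{The case $\alpha\gamma=1$}

Restricting the expectation in $\Lambda_n$ to $(c_n,Kc_n]$ and to $(b_n/K,b_n]$, with $K$ arbitrary, shows that
\begin{equation}\label{eq:Lambda}
nc_n^\theta+b_n^\theta=o(\Lambda_n).
\end{equation}
Since $\|A-A^{[1]}\|=O_P(b_n)$, we may work with $A^{[1]}=B+L$. Here $B$ keeps the entries of modulus at most $c_n$. By \eqref{eq:small}, $\|B-\E B\|=o_P(\Lambda_n^\gamma)$. If $\alpha=1$, then $\cN(\E B)=\rho_n$. If $\alpha>1$, then $\E B_{11}=\mu+O(c_n/n)$, so $\cN(\E B)=O(n^\gamma c_n)$. The sum $\sum_{i,j}|L_{ij}|^\theta$ has mean $\Lambda_n$ and variance $O(b_n^{2\theta})$, so it equals $(1+o_P(1))\Lambda_n$.

\emph{Upper bound.} For $1<\theta<2$ and $t_j\ge0$, we have $(\sum_jt_j)^\theta\le\sum_jt_j^\theta+\sum_{j\ne j'}t_jt_{j'}^{\theta-1}$. Apply this to each row of $|L|$. The cross terms have total mean $O(nc_n^\theta)$, and for $\theta=1$ there are none. By Lemma~\ref{l:det}(d), $\|L\|^\theta\le(1+o_P(1))\Lambda_n$. The triangle inequality gives the upper bound.

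\emph{Lower bound.} Consider the graph of off-diagonal entries with $|L_{ij}|>Kc_n$, and let $\mathcal M$ be its set of isolated edges. By independence and \eqref{eq:Lambda}, the entries of $L$ outside $\mathcal M$ contribute at most $(2K^{-\alpha}+o(1))\Lambda_n$ to the mean of $\sum|L_{ij}|^\theta$. The diagonal of $A^{[1]}$ has norm $o_P(\Lambda_n^\gamma)$ by Lemma~\ref{l:det}(d).

Apply Lemma~\ref{l:det}(c) and (a) to the partition formed by the edges of $\mathcal M$ and the set $I$ of all other vertices. Up to a relative error that vanishes in probability as $n\to\infty$ and then $K\to\infty$, the edges of $\mathcal M$ contribute $\Lambda_n$ to $\cN^\theta$. This suffices if $\alpha>1$. If $\alpha=1$, the class $I$ contributes at least
\[
(|I|/n)^2\rho_n-\|B-\E B\|-\sum_{i,j\in I}|L_{ij}|,
\]
and $\E(n-|I|)\le(K^{-1}+o(1))n$. Letting $K\to\infty$ proves (b).

\subsection{The case $\alpha\gamma>1$}

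Let $T=(A-\mu\one\one^\top)/c_n$. We first show that, for each fixed $\lambda\ge0$,
\begin{equation}\label{eq:lambda}
n^{-\gamma}\cN\big(T-\tfrac\lambda n\one\one^\top\big)\to\mathsf e(\lambda)\quad\text{in probability},
\end{equation}
where the constant depends only on $\cN,\alpha,p_+$ and $\lambda$. As in \cite{JL,CKS}, we reduce to a sparse graph.

\emph{Step 1: truncating the entries.} Define $W_{ij}$ by rounding $T_{ij}$ towards zero to a multiple of $\eps^3$ if $\eps<|T_{ij}|\le1/\eps$. Otherwise put $W_{ij}=0$. The difference $T-W$ consists of small entries, large entries and rounding errors. After centering, the small entries are controlled by \eqref{eq:small}. By Lemma~\ref{l:det}(d) and Rosenthal's inequality, the $\theta$th moments of the norms of the other two parts are, for large $n$, at most
\[
Cn\big(\eps^{(\alpha-1)\theta}+\eps^{\alpha-\theta}\big)\qquad\text{and}\qquad Cn\,\eps^{(3-\alpha)\theta}.
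\]
Since $\E T=0$, we get $\limsup_nn^{-\gamma}\E\|T-(W-\E W)\|\le C\eps^c$. It therefore suffices to prove \eqref{eq:lambda} with $W-\E W$ in place of $T$.

The entries of $W$ take finitely many nonzero values $J$. By tail balance, $n\P(W_{12}=J)\to2d\varrho(J)$ for some $d$ and $\varrho$ that depend only on $\alpha,p_+,\eps$. In particular $n\E W_{12}$ converges. Let $\tilde W$ be the matrix to which each edge $(i,j,J)$ of $G_n$ contributes $J$ at $(i,j)$ and at $(j,i)$.

Comparing both with the corresponding Poisson multigraph, we can couple $W$ and $\tilde W$ so that they differ in $o_P(n)$ entries. Their row sums have bounded moments of all orders. So $\|W-\tilde W\|=o_P(n^\gamma)$ by Lemma~\ref{l:det}(d) and Cauchy--Schwarz. It remains to show that $n^{-1}\Phi(V)$ converges in probability to a constant, where $V=\tilde W-\frac zn\one\one^\top$ and $z\in\R$ is fixed.

\emph{Step 2: discretizing the vectors.} Fix $2<s<\min\{r,q\}$. By Lemma~\ref{l:det}(d), outside an event of arbitrarily small probability we have $\|V\|\le Cn^\gamma$ and $\|V\|_{s\to s^*}\le Cn^{1-2/s}$. A maximizer in \eqref{eq:Phi} then satisfies $\|x\|_r\le Cn^{1/r}$ and $\|y\|_q\le Cn^{1/q}$.

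Replace the coordinates of modulus greater than $K$ by zero, and round the others towards zero to multiples of $1/K$. This does not increase the penalties. It moves $x$ and $y$ by at most $CK^{-c}n^{1/s}$ in $\ell_s$, so it changes $y^\top Vx$ by at most $CK^{-c}n$. Hence restricting \eqref{eq:Phi} to a finite grid changes $n^{-1}\Phi(V)$ by at most $CK^{-c}$. The restricted problem is $\max_\sigma\mathcal H_n(\sigma)$ with spins $\sigma_i=(x_i,y_i)$ and
\[
\psi(\sigma_e)=J(x_iy_j+x_jy_i),\qquad U(\nu)=-z\int x\,d\nu\int y\,d\nu-\int\big(w_r(x)+w_q(y)\big)\,d\nu .
\]
Theorem~\ref{thm:sparse} applies. Letting $K\to\infty$ and $\eps\downarrow0$ gives \eqref{eq:lambda}.

\emph{Step 3: conclusion.} If $\mu=0$, take $\mathsf e=\mathsf e(0)$. If $\mu<0$ and $\cN=M_r$, then $A/c_n=T-\frac{\lambda_n}n\one\one^\top$ with $\lambda_n=|\mu|n/c_n\to\infty$. For fixed $\lambda$, its value is eventually at most $M_r(T-\frac\lambda n\one\one^\top)$.

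Conversely, let $x$ attain the latter value. That value is nonnegative, so $\|\bar x\one\|_r\le\delta\coloneqq(n^{-\gamma}\|T\|/\lambda)^{1/2}$. The vector $(x-\bar x\one)/(1+\delta)$ is feasible, has zero sum, and is within $2\delta$ of $x$ in $\ell_r$. Hence
\[
M_r(A/c_n)\ge M_r\big(T-\tfrac\lambda n\one\one^\top\big)-4\delta\|T\|.
\]
Since $\|T\|=O_P(n^\gamma)$, the claim holds with $\mathsf e=\lim_{\lambda\to\infty}\mathsf e(\lambda)$.

To see that $\mathsf e>0$, note that the graph $\{|a_{ij}|>c_n\}$ has at least $cn$ isolated edges whp. The diagonal of $A$ has norm $O_P(n^\gamma)$. So Lemma~\ref{l:det}(c) and (a) give $\cN(A)\ge cn^\gamma c_n$ whp. This proves (c).

In both (b) and (c), the leading order of $\cN(A)^\theta$ is much larger than $b_n^\theta$. The last assertion of Theorem~\ref{thm:centered} therefore follows from Theorem~\ref{thm:fluct}.\qed

\section{Proof of Theorem \ref{thm:mean}}\label{s:mean}

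Since $\|-A\|=\|A\|$, we may assume $\mu>0$. Write $A=n\mu(\frac1n\one\one^\top+T)$, so that $\E T=0$. Put
\[
\beta=\frac{b_n}{n\mu}=n^{2/\alpha-1+o(1)},\qquad\tau=\frac{n^{1/\alpha-1+\eta}}\mu,
\]
where $\eta>0$ is a small constant depending on $\alpha$ and $\theta$. Then $\beta^\alpha=n^{2-\alpha+o(1)}$ and $n\tau^2=\beta n^{2\eta+o(1)}$.

Split $T=S+L$ at level $\tau$, and apply Lemma~\ref{l:decomp} to $a-\mu$. The components of $L$ have at most $\kappa$ vertices, $\|S\|_{2\to2}+\|S\one\|_\infty\lesssim\tau$, and $R(S)\le C$ whp. By Riesz--Thorin interpolation, $\|S\|_{s\to s}=o_P(1)$ for each $s\in(1,\infty)$.

For $x,y\in\R^n$, write $u=x-\one$, $v=y-\one$ and $\cV=\sum_iV_r(x_i)+\sum_iV_q(y_i)$. A direct expansion shows that the objective in \eqref{eq:Phi} for the matrix $\frac1n\one\one^\top+T$ equals
\begin{equation}\label{eq:obj}
\gamma n+\one^\top S\one+\big(y^\top Lx-\cV\big)+\mathrm{Err},\qquad\mathrm{Err}=n\bar u\bar v+\one^\top Su+v^\top S\one+v^\top Su .
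\end{equation}
Let $\Phi_*$ denote its maximum, so that $\cN(A)^\theta=\theta(n\mu)^\theta\Phi_*$.

\subsection{An a priori bound}

Let $\chi(t)=t^2$ for $|t|\le1$ and $\chi(t)=|t|^\theta$ for $|t|>1$. For $r<\infty$, the function $V_r(1+u)$ is comparable to $u^2$ on $|u|\le1$ and to $|u|^r$ elsewhere. For $r=\infty$ it equals $|u|$ wherever it is finite.

\begin{lemma}\label{l:elem}
For scalars $x,y$, put $\nu=V_r(x)+V_q(y)$.
\begin{enumerate}[(a)]
\item $|xy-1|\le C\nu^{1/2}$ if $\nu\le1$, and $|xy-1|\le C\nu^{1-\gamma}$ if $\nu\ge1$.
\item For every $\delta>0$ and $t\in\R$, $|t||xy-1|\le\delta\nu+C_\delta\chi(t)$.
\item If $x+y\ge0$, then $(x-1)(y-1)\le(1-c)\nu$.
\item $\varphi(t)=2t+O(\chi(t))$, and $\varphi(t)\sim2\gamma|t|^\theta$ as $|t|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the size of $V_r$ and $V_q$. Part (b) follows from (a) and Young's inequality.

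For (c), note that $\nu-(x-1)(y-1)=w_r(x)+w_q(y)+\gamma-xy$. This is nonnegative and vanishes only at $\pm(1,1)$. The ratio $(x-1)(y-1)/\nu$ tends to zero at infinity. Its upper limit at $(1,1)$ is $((r-1)(q-1))^{-1/2}<1$, read as zero if an exponent is infinite. Compactness gives (c).

The first claim in (d) follows from (b). For the second, rescale $x$ by $|t|^{\theta/r}$ and $y$ by $|t|^{\theta/q}$. The linear terms in $V_r,V_q$ are then of lower order than $|t|^\theta$.
\end{proof}

\begin{lemma}\label{l:apriori}
Put $\Xi=\sum_{i,j}\chi(L_{ij})+n\|S\one\|_\infty^2$. Then whp
\[
0\le\Phi_*-\gamma n-\one^\top T\one\le C\,\Xi,
\]
and some maximizer has $\cV\le C\Xi$. The same holds if any set of entries of $L$ is deleted symmetrically.
\end{lemma}

\begin{proof}
Changing the sign of $(x,y)$, we may assume $\bar x+\bar y\ge0$. By Lemma~\ref{l:elem}(c) and Jensen's inequality, $n\bar u\bar v\le(1-c)\cV$. Let $\delta>0$. Since each row of $L$ has at most $\kappa$ nonzero entries, Lemma~\ref{l:elem}(b) gives
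\begin{equation}\label{eq:Lbound}
|y^\top Lx-\one^\top L\one|\le\delta\cV+C\sum_{i,j}\chi(L_{ij}).
\end{equation}
Since $V_r(1+u)\ge c\min\{u^2,|u|\}$ and $\|S\one\|_\infty=o_P(1)$, whp $|\one^\top Su|+|v^\top S\one|\le\delta\cV+Cn\|S\one\|_\infty^2$.

Next we show that $|v^\top Su|\le\delta\cV$ whp. If $r,q\ge2$, this follows from $\|u\|_2^2+\|v\|_2^2\le C\cV$. Suppose $r<2$; the case $q<2$ is symmetric. Then $q>r^*>2$. Write $u=u'+u''$, where $u'$ keeps the coordinates of modulus at most one. Each of $\|u'\|_2^2$, $\|v\|_2^2$, $\|u''\|_r^r$ and $\|v\|_{r^*}^{r^*}$ is at most $C\cV$. Hence $|v^\top Su|\le C(\|S\|_{2\to2}+\|S\|_{r\to r})\cV$.

For small $\delta$, the objective \eqref{eq:obj} is therefore at most $\gamma n+\one^\top T\one+C\Xi-c\cV$. At $x=y=\one$ it equals $\gamma n+\one^\top T\one$. Both claims follow.
\end{proof}

\subsection{The case $\alpha\gamma<1$}

Here $\theta>\alpha>1$. Obtain $T^\eps$ from $T$ by deleting the entries at the positions where $|a_{ij}|>\eps b_n$. The matrix $n\mu(\frac1n\one\one^\top+T^\eps)$ differs from $A^{[\eps]}$ by $\mu$ in $O_P(1)$ entries. By Lemma~\ref{l:det}(b), this changes $\cN^\theta$ by $o_P(b_n^\theta)$.

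Apply Lemma~\ref{l:apriori} to $T^\eps$. We have $\one^\top T^\eps\one=O_P(\beta)$ and $n\|S\one\|_\infty^2\lesssim n\tau^2$. Both are $o_P(\beta^\theta)$ for small $\eta$. Also
\[
\E\sum_{i,j}\chi(T^\eps_{ij})\le C\eps^{\theta-\alpha}\beta^\theta+\beta^{\alpha+o(1)}.
\]
So $b_n^{-\theta}\big(\cN(A^{[\eps]})^\theta-n^{1+\theta}\mu^\theta\big)$ is negligible as $n\to\infty$ and then $\eps\downarrow0$. Proposition~\ref{p:split} gives (a).

\subsection{The case $\alpha\gamma\ge1$}

Now $\theta\le\alpha<2$ and $r,q>2$.

\begin{proposition}\label{p:expand}
$\Phi_*=\gamma n+\sum_{i<j}\varphi(T_{ij})+o_P(\beta^\theta)$.
\end{proposition}

\begin{proof}
Let $\Theta(L)=\max_{x,y}(y^\top Lx-\cV)$.

\emph{Step 1: removing $\mathrm{Err}$.} We claim that
\begin{equation}\label{eq:step1}
\Phi_*=\gamma n+\one^\top S\one+\Theta(L)+o_P(\beta^\theta).
\end{equation}
By \eqref{eq:obj}, it suffices to show that $\mathrm{Err}=o_P(\beta^\theta)$ at two points: the maximizer of Lemma~\ref{l:apriori}, and a maximizer of $\Theta(L)$. Since $\theta\le\alpha$, we have $\sum\chi(L_{ij})\lesssim\beta^\alpha$. Also $n\tau^2\le\beta^\alpha$. By Lemma~\ref{l:apriori} and \eqref{eq:Lbound}, both points satisfy $\cV\lesssim\beta^\alpha$. Hence $\|u\|_2^2+\|v\|_2^2\lesssim\beta^\alpha$ and $\bar u,\bar v=o_P(1)$. Therefore
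\begin{equation}\label{eq:err}
|\mathrm{Err}|\lesssim n^{-1}\|u\|_1\|v\|_1+\tau(\|u\|_1+\|v\|_1)+\tau\beta^\alpha .
\end{equation}
The inequality $\alpha+1/\alpha>2$ gives $\beta^\alpha\le n\tau$, and also $\tau\beta^\alpha\le n^{-c}\beta$ for small $\eta$. If $\theta=1$, then $\|u\|_1+\|v\|_1=\cV$, so $|\mathrm{Err}|\lesssim\tau\beta^\alpha$, as required.

Suppose $\theta>1$. At the first point, optimality gives $x_j=\phi_r(1+\bar v+(Ty)_j)$, where $\phi_r(s)=\operatorname{sgn}(s)|s|^{1/(r-1)}$. (If $r=\infty$, then $\phi_r(0)$ may be any point of $[-1,1]$.) Since $r>2$, the difference $|\phi_r(1+s)-1|$ is at most $(1-c)|s|$ near zero and at most $C|s|$ everywhere. As $\bar v$ is small, it follows that $|u_j|\le(1-c)|\bar v|+C|(Ty)_j|$. Summing over $j$ and adding the symmetric bound for $v$ gives
\[
\|u\|_1+\|v\|_1\le C(\|Tx\|_1+\|Ty\|_1).
\]
At the second point, the same bound holds with $L$ in place of $T$.

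Now $\|Sx\|_1\le\sqrt n\,\|S\|_{2\to2}\|x\|_2\lesssim n\tau$. By Lemma~\ref{l:elem}(b) with $y=1$,
\[
\|Lx\|_1\le\sum_{i,j}|L_{ij}|+C\cV+C\sum_{i,j}\chi(L_{ij})\lesssim n\tau .
\]
The same bounds hold for $y$. So \eqref{eq:err} gives $|\mathrm{Err}|\lesssim n\tau^2$, which is $o_P(\beta^\theta)$ for small $\eta$. This proves \eqref{eq:step1}.

\emph{Step 2: evaluating $\Theta(L)$.} The function $\Theta$ is additive over components, and equals $\varphi(t)$ on a single edge of weight $t$. Consider a component with edge weights $(t_e)$, and let $t$ be one of largest modulus. Compare its problem with the one in which only the edge of weight $t$ is kept. By \eqref{eq:Lbound}, maximizers of both problems have $\cV\le C\chi(t)$. By Lemma~\ref{l:elem}(a) and $\theta<2$, they satisfy $|x_jy_i-1|\le C|t|$ for all $i,j$ in the component.

Each remaining edge $e$ therefore contributes $2t_e+O(|t||t_e|)=\varphi(t_e)+O(|t||t_e|)$. Summing over components,
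\[
\Big|\Theta(L)-\sum_{i<j}\varphi(L_{ij})\Big|\le C\sum|t_e||t_f|,
\]
where the last sum is over distinct edges in a common component. Such edges are the first and last edges of a path with at most $\kappa$ edges. Since $n\P(L_{12}\ne0)\to0$, the sum over all such paths has mean at most
\[
Cn\,(n\E|L_{12}|)^2=\beta\,n^{2\eta(1-\alpha)+o(1)}=o(\beta).
\]

\emph{Step 3: the small entries.} We have $\sum_i|S_{ii}|=O_P(1)$. If $\theta=1$, then $\varphi(S_{ij})=2S_{ij}$. If $\theta>1$, then $\varphi(S_{ij})=2S_{ij}+O(S_{ij}^2)$ and $\sum S_{ij}^2\lesssim n\tau^2$. In either case $\one^\top S\one=\sum_{i<j}\varphi(S_{ij})+o_P(\beta^\theta)$. Since $\varphi(0)=0$, the proposition follows.
\end{proof}

By Lemma~\ref{l:elem}(d), the terms of $\sum_{i<j}\varphi(T_{ij})$ with $|a_{ij}|\le\eps b_n$ have total variance at most $C\eps^{2-\alpha}\beta^{2\theta}$ for large $n$. Each of the other terms equals $(2\gamma+o(1))\beta^\theta(|a_{ij}|/b_n)^\theta$. Poisson convergence, followed by $\eps\downarrow0$, gives
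\[
\frac1{2\gamma\beta^\theta}\sum_{i<j}\Big(\varphi(T_{ij})-\E\big[\varphi(T_{ij})\ind\{|a_{ij}|\le b_n\}\big]\Big)\tod\cS .
\]
The subtracted expectations sum to $O(\beta^{\alpha+o(1)})=o(n)$. Together with Proposition~\ref{p:expand} and $\beta^\theta=o(n)$, this proves (b).\qed

\section{Proof of Theorem \ref{thm:sparse}}\label{s:sparse}

The notation for matrices is not used in this section, and some letters are reassigned. As in \cite{Ho}, we compare the sizes $n$ and $N=kn$, but by a different method. We sample a configuration $X$ from the Gibbs measure of $G_N$ and split $[N]$ into $k$ blocks. We then replace the edges, a batch at a time, by edges inside the blocks. The new edges are drawn so that $X$ keeps its energy. The main task is to show that, to an observer who does not see $X$, they still look independent and uniform.

Three known ideas enter. The first is pinning \cite{Mon,RT}. The second is the use of transportation inequalities to control conditioning on variables of low entropy \cite{Mar,Aus}. The third is the calibration of a nearly optimal predictor \cite{HKRR}.

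We write $\sH$, $\sI$ and $\sD$ for entropy, mutual information and relative entropy, and $\sD(Y\mid\cF\,\|\,Q)=\E\,\sD(\Law(Y\mid\cF)\,\|\,Q)$. Besides the chain rule, convexity and Pinsker's inequality, we use two facts \cite{BLM}.
\begin{itemize}
\item \emph{Donsker--Varadhan inequality:} $Q(g)\le\sD(Q\|Q_0)+\log Q_0(e^g)$.
\item \emph{Marton's inequality:} if $Q_0$ is a product law on $m$ coordinates, then $Q$ and $Q_0$ can be coupled with expected Hamming distance at most $(m\,\sD(Q\|Q_0)/2)^{1/2}$.
\end{itemize}

\subsection{Setup}

Adding a vertex changes $Nf_N$ by $O(1)$, since one can resample the edges that touch it. We can therefore choose a sequence $n\to\infty$ and even integers $k=k(n)$ such that, with $N=kn$,
\[
f_n\to\liminf_mf_m,\qquad f_N\to\limsup_mf_m .
\]
It suffices to prove $\lim f_N\le\lim f_n$. All objects below are sequences indexed by these $n$. We fix a nonprincipal ultrafilter and interpret $\lim$, $o(1)$ and ``for large $n$'' along it, so that every bounded sequence has a limit.

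Given $G_N$, let $X$ have law proportional to $e^{\mathcal H_N}$. Let $\omega$ consist of $(G_N,X)$ and a supply of independent auxiliary variables. An auxiliary variable is \emph{fresh} if it has not yet been used.

Independently of $\omega$, take a uniform bijection $\pi:[k/2]\times[n]\times\{0,1\}\to[N]$ and independent fair bits $\xi=(\xi_{\iota t})_{\iota\in[k/2],\,t\in[n]}$. Define blocks
\[
B_\iota^+=\{\pi(\iota,t,\xi_{\iota t}):t\in[n]\},\qquad B_\iota^-=\{\pi(\iota,t,1-\xi_{\iota t}):t\in[n]\}.
\]
Let $\Pi$ be the resulting partition into $k$ \emph{unlabeled} blocks. Every object we construct will be a function of $(\omega,\Pi)$.

Let $P^B$ be $P$ conditioned on both endpoints lying in $B$, and let $P_\Pi=k^{-1}\sum_{B\in\Pi}P^B$. For an array $u$ and a bounded function $g$, define probability measures on edges by
\[
P_{u,g}(e)\propto e^{g(u_e)}P(e),\qquad P^B_{u,g}(e)\propto e^{g(u_e)}P^B(e),\qquad Q_{u,g}=\frac1k\sum_{B\in\Pi}P^B_{u,g}.
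\]
A \emph{labeling} is an array $Z\in\cZ^N$, where the finite set $\cZ$ does not depend on $n$.

A \emph{perturbation} is a random $\xi'$, possibly on an extended space, such that $(\omega,\pi,\xi')$ has the law of $(\omega,\pi,\xi)$ and $\E|\xi-\xi'|\le Nn^{-1/2}$. Here $|\cdot|$ is the Hamming distance. A prime on an object means that it is recomputed from $(\omega,\pi,\xi')$. We write $x\prec N$ if, for some $c>0$ and large $n$, the bound $x\le Nn^{-c}$ holds for all perturbations.

An array $Y$ with $O(N)$ entries is \emph{stable} if $\E\sum_b\operatorname{dist}(Y_b,Y'_b)\prec N$. The distance is discrete for labels and edges, and $\ell_1$ for probability vectors. For example, $X$ is stable because $X'=X$.

We shall use the following form of Fano's bound. Suppose two arrays with $O(N)$ entries differ in $\prec N$ places on average, and each entry of one has at most $Cn^2$ possible values given the conditioning. Then the entrywise conditional entropies sum to $\prec N$. In particular, $\sH(\xi'\mid\xi)\prec N$.

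\subsection{Auxiliary results}

The first lemma says that a stable array looks the same on almost all blocks. Let $\lambda^B_u$ be the empirical law of $u$ on $B$.

\begin{lemma}\label{l:equi}
Let $u$ be a stable labeling, or a stable array of probability vectors on a fixed finite set. For every weakly continuous function $\Gamma$,
\[
\E\,\frac1k\sum_{B\in\Pi}\big|\Gamma(\lambda_u^B)-\Gamma(\lambda_u)\big|\to0 .
\]
\end{lemma}

\begin{proof}
By compactness, it suffices to treat averages of a Lipschitz function of $u_i$. So let $u$ be real-valued with $|u_i|\le1$. Put $D_\iota=\sum_{B_\iota^+}u_i-\sum_{B_\iota^-}u_i$, and let $S_\iota\in\{\pm1\}$ be its sign.

The vector $S$ has entropy at most $k/2$, so $\sI(\xi;S\mid\omega,\pi)\le k/2$. Apply Marton's inequality conditionally on $(\omega,\pi,S)$. This gives a uniform $\xi'$, independent of $(\omega,\pi,S)$, with $\E|\xi-\xi'|\le\sqrt{Nk}=Nn^{-1/2}$. Thus $\xi'$ is a perturbation.

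Flipping all the bits $\xi'_{\iota t}$, $t\in[n]$, leaves $\Pi'$ and $u'$ unchanged and reverses the sign of $D'_\iota$. Hence $\E S_\iota D'_\iota=0$, and
\[
\E\sum_\iota|D_\iota|=\E\sum_\iota S_\iota(D_\iota-D_\iota')\le\E\|u-u'\|_1+4\E|\xi-\xi'|=o(N).
\]
Given $(\omega,\Pi)$, the pair $(B_\iota^+,B_\iota^-)$ is a uniform pair of distinct blocks. So the averages of $u$ over two random blocks differ by $o(1)$ in mean. Jensen's inequality completes the proof.
\end{proof}

To sample from a law $Q$ on a finite set, we take independent exponential variables $(\zeta_e)$ and output the minimizer of $\zeta_e/Q(e)$. With the same variables, two laws $Q,Q'$ both output $e$ with probability at least $\min\{Q(e),Q'(e)\}/\sum_f\max\{Q(f),Q'(f)\}$. So their outputs differ with probability at most $\|Q-Q'\|_1$; compare \cite{KT}.

To \emph{plant} an edge from $(Z,g)$, we choose a fresh uniform vertex, let $B$ be its block, and sample from $P^B_{Z,g}$ in this way with fresh variables. Given the earlier data, the edge has law $Q_{Z,g}$.

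\begin{lemma}\label{l:sample}
\begin{enumerate}[(a)]
\item Let $Z$ be a stable labeling and $g$ a fixed function. A list $(\tilde e_b)$ of $O(N)$ edges planted from $(Z,g)$ is stable, and $\sum_b\sH(\tilde e'_b\mid\tilde e_b,\pi)\prec N$.
\item A stable array of probability vectors on a fixed finite set can be approximated uniformly, to any fixed accuracy, by a stable labeling computed from it and fresh variables.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the $b$th output will be a function of the earlier data $W$ and a fresh variable $\zeta_b$. Let $\eps_b(W,W')$ be the probability that $W$ and $W'$ give different outputs when $\zeta_b$ is drawn independently of both. A perturbation may depend on $\zeta=(\zeta_b)$, but $\sI(\zeta;W,W')\le\sH(\xi'\mid\xi)$. The Donsker--Varadhan inequality, applied given $(W,W')$ to the number of changed outputs, yields
\[
\E\,\#\{\text{changed outputs}\}\le\sH(\xi'\mid\xi)+(e-1)\,\E\sum_b\eps_b(W,W').
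\]

For (a), averaging over the chosen vertex gives $\eps_b\le C_g\big(|\xi-\xi'|+\#\{i:Z_i\ne Z'_i\}\big)/N$. This proves stability. The edges $\tilde e_b$ and $\tilde e'_b$ lie in the same set $B_\iota^+\cup B_\iota^-$, which has $2n$ elements and is determined by $\pi$ and $\tilde e_b$. Fano's bound gives the entropy estimate.

For (b), round each coordinate to a grid of mesh $\eta$ after an independent uniform shift, and project back onto the simplex. Then $\eps_b$ is at most $\eta^{-1}$ times the $\ell_1$ distance between the inputs.
\end{proof}

\begin{lemma}\label{l:pin}
Let $Z$ be a labeling and $\mathcal O$ a random variable. Let $v_1,v_2,\dots$ be independent uniform vertices, independent of both. Put $\cF_t=(\mathcal O,(v_s,Z_{v_s})_{s\le t})$ and $H(t)=N^{-1}\sum_i\sH(Z_i\mid\cF_t)$. Then $H$ is nonincreasing, and for every random variable $V$ and every $\ell\ge1$,
\[
\frac1N\sum_i\sI(Z_i;V\mid\cF_t)\le H(t)-H(t+\ell)+\frac{\sI(Z;V\mid\cF_t)}\ell .
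\]
\end{lemma}

\begin{proof}
Conditioning reduces entropy, so $H$ is nonincreasing. Let $w$ be a list of $\ell$ uniform vertices, independent of everything else. By subadditivity and the chain rule,
\begin{align*}
\frac\ell N\sum_i\sH(Z_i\mid\cF_t,V)&\ge\sH(Z_w\mid\cF_t,V,w)\ge\sH(Z_w\mid\cF_t,w)-\sI(Z;V\mid\cF_t)\\
&=\sum_{s=0}^{\ell-1}H(t+s)-\sI(Z;V\mid\cF_t)\ge\ell H(t+\ell)-\sI(Z;V\mid\cF_t).
\end{align*}
Divide by $\ell$ and subtract from $H(t)$.
\end{proof}

\subsection{Replacing one batch of edges}

A \emph{state} is a pair $(G,K)$ of lists with deterministic lengths. The list $G=(e_1,\dots,e_M)$ consists of \emph{old} edges, taken from distinct positions of $G_N$ that are chosen using auxiliary variables only. The list $K$ is a concatenation of a bounded number of planted lists as in Lemma~\ref{l:sample}(a). Every old edge has the same expected energy $\bar\psi\coloneqq\E\psi(X_{e_1})$. Define
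\[
\Delta=\sD\big(G,K\mid\Pi\,\big\|\,P^{M}\otimes P_\Pi^{|K|}\big),\qquad\Psi=\sD\big(G,K\mid X,\Pi\,\big\|\,P^M\otimes P_\Pi^{|K|}\big).
\]
Neither quantity increases when old edges are deleted, or are shuffled by a fresh uniform permutation. After a shuffle, $G$ is exchangeable given $(X,\Pi,K)$. The numbers
\[
h_l=\sD(e_{l+1}\mid X,\Pi,K,G_{\le l}\,\|\,P),\qquad0\le l<M,
\]
are then nondecreasing in $l$. Deleting $e_M$ lowers $\Psi$ by exactly $h_{M-1}$.

\begin{proposition}\label{p:replace}
For each $\delta\in(0,1/2)$ there is $\eps_0>0$ with the following property. Let $(G,K)$ be a shuffled state with $M\ge\delta N$ and $h_{M-1}\le1/\delta$. Then there are integers $l\ge0$ and $L\ge\eps_0N$ with $0\le M-l-L\le3\delta L$, and a list $\tilde E$ of $L$ edges planted from a stable labeling, such that for large $n$:
\begin{enumerate}[(a)]
\item $|\E\psi(X_{\tilde e})-\bar\psi|\le C\delta$ for each $\tilde e\in\tilde E$, where $C$ depends only on $\psi$;
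\item passing from $(G,K)$ to $(G_{\le l},K\tilde E)$ increases $\Psi$ by at most $3\delta L$;
\item this passage increases $\Delta$ by at most $3\delta L$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choosing the planting law.} A \emph{predictor at time $l<M$} is a triple $(Z,g,R)$. Here $Z$ is a stable labeling computed from $(X,\Pi,K,G_{\le l})$ and fresh variables. The number $R\ge1$ and the function $g:\mathcal J\times\cZ^2\to[-R,R]$ do not depend on $n$. Its \emph{score} is
\[
\lim\E\big[g(Z_{e_M})-\log P(e^{g(Z_\cdot)})\big]-\delta\log R .
\]
By exchangeability, $e_M$ can be replaced here by any of $e_{l+1},\dots,e_M$. By the Donsker--Varadhan inequality, the expectation is at most $h_l\le1/\delta$.

Let $l_j=M-\lfloor\delta^jN\rfloor$ for $j\ge1$, and let $\mathcal E_j$ be the supremum of the scores at time $l_j$. Then $0\le\mathcal E_1\le\mathcal E_2\le\dots\le1/\delta$. Set
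\[
R_0=e^{(1+1/\delta)/\delta},\qquad t_0=\delta/R_0^2,\qquad\eta=\delta t_0/4 .
\]
Some $j\le\lceil1/(\delta\eta)\rceil$ satisfies $\mathcal E_{j+1}-\mathcal E_j\le\eta$. Put $l=l_j$ and $L=l_{j+1}-l_j$. These have the required sizes. Fix a predictor $(Z,g,R)$ at time $l$ with score at least $\mathcal E_j-\eta$. Then $R\le R_0$. Let $\tilde E=(\tilde e_1,\dots,\tilde e_L)$ be planted from $(Z,g)$.

Let $\hat Z$ be any stable labeling computed from $(X,\Pi,K,G_{\le l+L})$, the fresh variables used since the start of this step, and further fresh variables. Let $\phi$ be a fixed function with $|\phi|\le R$. We claim that
\begin{equation}\label{eq:calib}
\lim\big|\E\,\phi(\hat Z_{e_M})-\E\,P_{Z,g}(\phi(\hat Z_\cdot))\big|\le2\delta .
\end{equation}
Indeed, $((Z,\hat Z),\,g+t_0\phi,\,(1+t_0)R)$ is a predictor at time $l_{j+1}$. So its score exceeds that of $(Z,g,R)$ by at most $2\eta$. Hoeffding's lemma gives $\log P_{Z,g}(e^{t_0\phi})\le t_0P_{Z,g}(\phi)+t_0^2R^2/2$. Hence the difference in \eqref{eq:calib} has limit at most $\delta+t_0R^2/2+2\eta/t_0\le2\delta$. The same applies to $-\phi$. By Lemma~\ref{l:sample}(b), \eqref{eq:calib} also holds for stable arrays of probability vectors and continuous $\phi$.

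\emph{Step 2: proof of (a) and (b).} Lemma~\ref{l:equi}, applied to $(Z,X)$, gives $\E\psi(X_{\tilde e})=\E P_{Z,g}(\psi(X_\cdot))+o(1)$. Now (a) follows from \eqref{eq:calib} with $\hat Z=X$ and $\phi=\psi/\max\{1,\|\psi\|_\infty\}$.

Deleting the old edges after $e_l$ lowers $\Psi$ by at least $Lh_l$. By convexity, appending $\tilde E$ raises it by at most $L\,\E\sD(Q_{Z,g}\|P_\Pi)$. Using Lemma~\ref{l:equi}, and then \eqref{eq:calib} with $\phi=g$, we obtain
\begin{align*}
\E\sD(Q_{Z,g}\|P_\Pi)&=\E\frac1k\sum_B\sD(P^B_{Z,g}\|P^B)=\E\sD(P_{Z,g}\|P)+o(1)\\
&\le\E\big[g(Z_{e_M})-\log P(e^{g(Z_\cdot)})\big]+2\delta+o(1)\le h_l+2\delta+o(1).
\end{align*}
This proves (b).

\emph{Step 3: an interpolation for (c).} Take fresh uniform vertices $v_1,v_2,\dots$, and put $Y_t=(v_s,Z_{v_s})_{s\le t}$. The deterministic integer $t=o(N)$ is chosen below. Define
\[
D(a,b)=\sD\big(e_{l+1},\dots,e_{l+a},\tilde e_1,\dots,\tilde e_b\mid\Pi,K,G_{\le l},Y_t\,\big\|\,P^a\otimes P_\Pi^b\big).
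\]
Deleting the old edges after $e_l$ lowers $\Delta$ by at least $D(L,0)-t\log|\cZ|$. Appending $\tilde E$ raises it by at most $D(0,L)$. For $0\le a<L$, put $b=L-1-a$ and $\mathcal O_a=(\Pi,K,G_{\le l+a},\tilde E_{\le b})$. By the chain rule,
\begin{equation}\label{eq:tele}
D(0,L)-D(L,0)=\sum_{a=0}^{L-1}(\tilde\kappa_a-\kappa_a),
\end{equation}
where
\[
\tilde\kappa_a=\sD(\tilde e_{b+1}\mid\mathcal O_a,Y_t\,\|\,P_\Pi)\le2R,\qquad\kappa_a=\sD(e_{l+a+1}\mid\mathcal O_a,Y_t\,\|\,P)\ge0 .
\]

For a perturbation, let $Z^{\rm d}$ record the vertices at which $Z_i\ne Z_i'$, together with both labels. By Fano's bound and Lemma~\ref{l:sample}(a), there is $c\in(0,1/4)$ such that, for all perturbations and large $n$,
\begin{equation}\label{eq:ent}
\sH(\xi'\mid\xi)+\sH(Z^{\rm d})+\sH(K'\mid K,\pi)+\sum_{s\le L}\sH(\tilde e_s'\mid\tilde e_s,\pi)\le Nn^{-4c}.
\end{equation}
Let $\ell=\lceil Nn^{-3c}\rceil$, and let $H_a$ be the function of Lemma~\ref{l:pin} for $\mathcal O=\mathcal O_a$. Each $H_a$ is nonincreasing with values in $[0,\log|\cZ|]$. So some $t\in\{s\ell:0\le s<n^{2c}\}$ satisfies
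\[
\frac1L\sum_a\big(H_a(t)-H_a(t+\ell)\big)\le n^{-2c}\log|\cZ|.
\]
We fix this $t$, which is $o(N)$. Call $a$ \emph{good} if $H_a(t)-H_a(t+\ell)\le n^{-c}$. All but $o(L)$ indices are good.

By \eqref{eq:tele}, it remains to prove $\tilde\kappa_a-\kappa_a\le2\delta+o(1)$ for the good index $a=a(n)$ at which this difference is largest. Put $\cF=(\mathcal O_a,Y_t)$ and $\nu_i=\Law(Z_i\mid\cF)$. By Lemma~\ref{l:pin},
\begin{equation}\label{eq:pin}
\frac1N\sum_i\sI(Z_i;V\mid\cF)\le Cn^{-c}\qquad\text{whenever}\quad\sI(Z;V\mid\cF)\le CNn^{-4c}.
\end{equation}

\emph{Step 4: the array $\nu$ is stable.} Fix a perturbation, and let $\mathcal G=(\cF,\cF',\pi,\xi,\xi',Z^{\rm d})$. The old edges and the vertices $v_s$ are unaffected by the perturbation, and $Y'_t$ is determined by $Y_t$ and $Z^{\rm d}$. So $\mathcal G$ is generated by $\cF$ and $V=(\pi,\xi,\xi',Z^{\rm d},K',\tilde E'_{\le b})$.

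Given $\Pi$, the pair $(\pi,\xi)$ is independent of $\omega$. Hence $\sI(Z;\pi,\xi\mid\cF)=0$, and \eqref{eq:ent} gives $\sI(Z;V\mid\cF)\le Nn^{-4c}$. By \eqref{eq:pin} and Pinsker's inequality,
\[
\E\sum_i\|\nu_i-\Law(Z_i\mid\mathcal G)\|_1\le CNn^{-c/2}.
\]
The definition of a perturbation is symmetric in $\xi$ and $\xi'$. So the same bound holds for $\nu_i'=\Law(Z_i'\mid\cF')$ and $\Law(Z_i'\mid\mathcal G)$. Finally, $\E\|\Law(Z_i\mid\mathcal G)-\Law(Z'_i\mid\mathcal G)\|_1\le2\P(Z_i\ne Z'_i)$. Since $Z$ is stable, so is $\nu$.

\emph{Step 5: comparing $\tilde\kappa_a$ with $\kappa_a$.} Let $V$ consist of one uniformly chosen vertex from each block, together with its label. Then $\sI(Z;V\mid\cF)\le k\log|\cZ|$, and $k=N/n\le Nn^{-4c}$. By \eqref{eq:pin} and Pinsker's inequality, $\|\Law(Z_i,Z_j\mid\cF)-\nu_i\otimes\nu_j\|_1$ tends to zero in mean, on average over pairs $i,j$ in a common block. Taking for $V$ a single uniform vertex and its label gives the same conclusion on average over all pairs.

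For probability vectors $\alpha_1,\alpha_2$ on $\cZ$, define
\[
\phi(J,\alpha_1,\alpha_2)=\log\sum_{z_1,z_2}\alpha_1(z_1)\alpha_2(z_2)e^{g(J,z_1,z_2)},
\]
so that $|\phi|\le R$. The pairwise estimates show that $\E[e^{g(Z_e)}\mid\cF]-e^{\phi(\nu_e)}\to0$ in mean, both for $e\sim P$ and for $e\sim P_\Pi$. By Chebyshev's inequality, they also show that the empirical law of $Z$ is within $o_P(1)$ of the average of the $\nu_i$, both on $[N]$ and on a uniformly chosen block. So the normalizing constants of $P_{Z,g}$ and $P_{\nu,\phi}$ agree up to $o_P(1)$, and likewise on such a block. All densities lie in $[e^{-2R},e^{2R}]$. Therefore
\begin{equation}\label{eq:post}
\E\big\|\E[P_{Z,g}\mid\cF]-P_{\nu,\phi}\big\|_1\to0,\qquad\E\big\|\E[Q_{Z,g}\mid\cF]-Q_{\nu,\phi}\big\|_1\to0 .
\end{equation}

The law of $\tilde e_{b+1}$ given $\cF$ is $\E[Q_{Z,g}\mid\cF]$. By \eqref{eq:post}, and by Lemma~\ref{l:equi} applied to the stable array $\nu$,
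\[
\tilde\kappa_a=\E\frac1k\sum_B\sD(P^B_{\nu,\phi}\|P^B)+o(1)=\E\,\sD(P_{\nu,\phi}\|P)+o(1).
\]
On the other hand, $\nu$ is $\cF$-measurable, and it is computed from $(X,\Pi,K,G_{\le l+a})$ and fresh variables. So $e_{l+a+1}$ and $e_M$ have the same joint law with $\nu$. Using the Donsker--Varadhan inequality, then \eqref{eq:calib}, and then \eqref{eq:post}, we get
\begin{align*}
\kappa_a&\ge\E\big[\phi(\nu_{e_M})-\log P(e^{\phi(\nu_\cdot)})\big]\\
&\ge\E\big[P_{Z,g}(\phi(\nu_\cdot))-\log P(e^{\phi(\nu_\cdot)})\big]-2\delta-o(1)=\E\,\sD(P_{\nu,\phi}\|P)-2\delta-o(1).
\end{align*}
Hence $\tilde\kappa_a-\kappa_a\le2\delta+o(1)$, which proves (c).
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Fix $\delta\in(0,1/2)$. In this proof $C$ depends only on the model. Start from the state $(G_N,\varnothing)$, for which $\Delta=0$ and $\Psi=\sI(X;G_N)\le N\log|\Sigma|$. Repeat the following round.
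\begin{enumerate}
\item Shuffle the old edges. Delete the last one as long as $M>0$ and $h_{M-1}>1/\delta$.
\item If $M<\delta N$, delete all remaining old edges and stop. Otherwise apply Proposition~\ref{p:replace}.
\end{enumerate}
There are at most $d/\eps_0+1$ rounds, a number that does not depend on $n$. In total, the applications of the proposition raise each of $\Delta$ and $\Psi$ by at most $3\delta dN$. Each deletion in the first step lowers $\Psi\ge0$ by more than $1/\delta$, so there are at most $C\delta N$ of them. At most $C\delta N$ edges are lost in the second step. Since $\Psi=\Delta+\sI(X;G,K\mid\Pi)$, the final list $K$ satisfies
\begin{gather*}
0\le\lfloor dN\rfloor-|K|\le C\delta N,\qquad\sD(K\mid\Pi\,\|\,P_\Pi^{|K|})\le C\delta N,\\
\E\sum_{e\in K}\psi(X_e)\ge\lfloor dN\rfloor\bar\psi-C\delta N,\qquad\sH(X\mid K,\Pi)\ge\sH(X\mid G_N)-C\delta N .
\end{gather*}

Define
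\[
\Upsilon(K)=\log\sum_\sigma\exp\Big(\sum_{e\in K}\psi(\sigma_e)+n\sum_{B\in\Pi}U(\lambda^B_\sigma)\Big).
\]
Apply the Gibbs variational principle to the law of $X$ given $(K,\Pi)$, and use Lemma~\ref{l:equi} for $X$. This gives
\[
\E\Upsilon(K)\ge\lfloor dN\rfloor\bar\psi+N\,\E U(\lambda_X)+\sH(X\mid G_N)-C\delta N=Nf_N-C\delta N .
\]
By Marton's inequality, we can couple $K$ with a list $K^0$ of conditional law $P_\Pi^{|K|}$ so that they differ in at most $C\sqrt\delta N$ places on average. Thus $\E\Upsilon(K)\le\E\Upsilon(K^0)+C\sqrt\delta N$.

The quantity $\Upsilon(K^0)$ is a sum over the blocks. Each block carries a $\mathrm{Bin}(|K|,1/k)$ number of independent uniform edges. Hence $\E\Upsilon(K^0)\le Nf_n+C\delta N+Ck\sqrt n$. We conclude that $\lim f_N\le\lim f_n+C\sqrt\delta$. Since $\delta$ is arbitrary, $f_N$ converges.

For the maximum, apply this result to $(\beta\psi,\beta U)$. The corresponding free energy, divided by $\beta$, is within $\beta^{-1}\log|\Sigma|$ of $N^{-1}\E\max\mathcal H_N$. Letting $\beta\to\infty$ shows that the latter converges. Changing one edge changes the maximum by at most $2\|\psi\|_\infty$, so its variance is $O(N)$. This gives convergence in probability.
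\end{proof}

\end{document}
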